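\documentclass[11pt,oneside,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Mainthm}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
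\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ux}{\underline x}
\newcommand{\ut}{\underline t}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Image}{Image}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Test ideals of excellent schemes via a single alteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a normal excellent scheme with a dualizing complex, we show that the intersection of the trace images of all alterations is the trace image of one alteration. Nothing is assumed about the characteristic or the residue fields, and no perturbation is needed. This answers a question of Blickle, Schwede and Tucker.
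\end{abstract}

\maketitle

\section{Introduction}

Blickle, Schwede and Tucker \cite{BST} found one formula, an intersection of trace images over alterations, which gives both the multiplier ideal of a complex variety and the test ideal of an $F$-finite scheme. They proved that the intersection stabilizes in these two cases, and they asked whether it does so in mixed characteristic \cite[Question 9.1]{BST}. We prove that it stabilizes on every excellent scheme with a dualizing complex.

\begin{Mainthm}[Theorem \ref{thm.main}, Corollaries \ref{cor.pairs} and \ref{cor.properties}]
Let $X$ be a normal integral excellent scheme with a dualizing complex, and let $\Delta$ be a $\bQ$-divisor with $K_X+\Delta$ $\bQ$-Cartier. For an alteration $\pi\colon Y\to X$ with $Y$ normal, put
\[
J_Y(\Delta)=\Image\Big(\pi_*\cO_Y(\lceil K_Y-\pi^*(K_X+\Delta)\rceil)\xrightarrow{\ \Tr_\pi\ }K(X)\Big).
\]
Then there is one $Y$ with $J_Y(\Delta)\subseteq J_{Y'}(\Delta)$ for all $Y'$. In particular $\tau(X;\Delta):=\bigcap_{Y'}J_{Y'}(\Delta)$ is coherent. It has the following properties.
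\begin{enumerate}
\item At a point of residue characteristic zero, its stalk is the multiplier ideal.
\item At a point $x$ of positive residue characteristic, its completion is the $+$-test ideal of $\widehat{\cO}_{X,x}$, that is, the intersection of the trace images of all finite covers of $\widehat{\cO}_{X,x}$.
\item It commutes with regular base change, and $\tau(X;\Delta+\varepsilon G)=\tau(X;\Delta)$ for each Cartier divisor $G\ge0$ and all small rational $\varepsilon>0$.
\end{enumerate}
If $X$ is of finite type over an excellent scheme of dimension at most two, such as $\Spec\bZ$ or $\Spec\bZ_p$, then $Y$ may be taken regular. If $X$ has characteristic $p$, then $\pi$ may be taken finite and separable.
\end{Mainthm}

The scheme $X$ need not be local, or of finite type over a local ring, or $F$-finite modulo $p$. It may also have infinitely many residue characteristics, and then one alteration serves for all primes.

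The closest earlier result is due to Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{BMP24}. For $X$ of finite type over a discrete valuation ring of mixed characteristic, they prove stabilization after inserting a factor $p^{\varepsilon}$ before the trace. The unperturbed statement is the motivating question of their paper. By (c), their ideal equals $\tau(X;\Delta)$. The local ideals in (b) come from \cite{MaS,BMP23}, and a coherent variant for quasi-projective schemes was constructed in \cite{HLS}. In characteristic $p$, the theorem removes the $F$-finiteness hypothesis from \cite[Theorem 4.6]{BST}; see \cite{Smi,DT} for earlier results that do without it.

One consequence concerns splinters, the rings that split off from all of their finite extensions. For $p$-almost splinters of finite type over a discrete valuation ring it is in \cite{BMP24}.

\begin{cor*}[Corollary \ref{cor.splinter}]
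Let $X$ be a normal integral $\bQ$-Gorenstein excellent $\bZ_{(p)}$-scheme with a dualizing complex. Then the locus where $\cO_{X,x}$ is a splinter is open.
\end{cor*}

The proof is an induction on dimension, driven by Proposition \ref{prop.section}. If a local scheme is fibered by curves, then the top local cohomology of its absolute integral closure embeds, linearly over the base, in the corresponding module at the generic point of the closed fiber. We deduce this from Bhatt's theorem on killing coherent cohomology by finite covers \cite{Bha20}. Gabber's method of partial algebraization \cite{ILO} supplies the fibrations. The embedding gives local stabilization modulo any power of $p$. Together with almost purity \cite{BS}, it also removes perturbations.

Two more steps are needed. To pass from a point of characteristic $p$ to an open subset of its closure, we use ultraproducts of absolute integral closures, a device of Schoutens \cite{Sch}. At a point of characteristic zero, we reduce by adjunction to the exceptional divisors of a resolution, where \cite{BMP24} and Hara's theorem \cite{Har} apply. The Noetherian induction which assembles these steps follows \cite{HL,BST}.

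\section{The trace map and absolute integral closures}

All schemes are separated, and excellent schemes are Noetherian. We write $R^+$ and $Y^+$ for absolute integral closures. The symbol $[a/\ux]$ denotes the \v Cech class of $a/(x_1\cdots x_d)$, and $q$ denotes a power of $p$. For a scheme $Y$ over a local ring $(R,\fm)$, we abbreviate $H^i(\RG_\fm\RG(Y,-))$ to $H^i_\fm(Y,-)$.

\subsection{Sufficient alterations}
Let $X$ be integral and excellent with a dualizing complex $\omega_X^\bullet$. Then $\dim X<\infty$. We shift $\omega_X^\bullet$ so that its lowest cohomology sheaf $\omega_X$ lies in degree zero. An \emph{alteration} is a proper, dominant, generically finite map $\pi\colon Y\to X$ with $Y$ integral. Set $\omega_Y^\bullet=\pi^!\omega_X^\bullet$ and
\[
J_Y=\Image(\Tr_\pi\colon\pi_*\omega_Y\to\omega_X).
\]
We refer to \cite[Section 2]{BST} for the trace and its twists by divisors. If $Y'$ dominates $Y$, then $J_{Y'}\subseteq J_Y$. Any two alterations are dominated by a normal one.

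\begin{definition}
An alteration $Y$ is \emph{sufficient at} $x\in X$ if $(J_Y)_x\subseteq(J_{Y'})_x$ for all alterations $Y'$. It is \emph{sufficient} if this holds at every point.
\end{definition}

An alteration of an open subset or a localization of $X$ is dominated by the restriction of an alteration of $X$: apply Chow's lemma and take a closure. We extend alterations in this way without comment. In particular, sufficiency at $x$ can be tested over $\cO_{X,x}$.

\subsection{Duality}
Let $X=\Spec R$ with $(R,\fm)$ local of dimension $d$. Put
\[
N_Y(R)=\ker\big(H^d_\fm(R)\to H^d_\fm(Y,\cO_Y)\big),\qquad N(R)=\bigcup_YN_Y(R),\qquad \widehat\tau(R)=\bigcap_YJ_Y\widehat R.
\]
The module $H^d_\fm(\omega_R^\bullet)$ is an injective hull of $R/\fm$, and $H^d_\fm(R)=\Hom_R(\omega_R,H^d_\fm(\omega_R^\bullet))$. By local and Grothendieck duality, $N_Y(R)$ is the annihilator of $J_Y$ under this pairing. Hence $\widehat\tau(R)$ is the annihilator of $N(R)$, and $Y$ is sufficient if and only if $N_Y(R)=N(R)$. Whenever we use this notation, $R$ is an excellent domain with a dualizing complex.

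\begin{lemma}\label{lem.zero}
If $x$ has residue characteristic zero and $Y\times_X\Spec\cO_{X,x}$ is regular, then $Y$ is sufficient at $x$.
\end{lemma}
\begin{proof}
Localize at $x$. By flattening \cite{RG}, any alteration is dominated by a composite $Y''\to Y_1\to Y$, where $Y_1$ is normal, $Y_1\to Y$ is proper birational and $Y''\to Y_1$ is finite. The normalized field trace splits $\cO_{Y_1}\to\cO_{Y''}$, so $J_{Y''}=J_{Y_1}$. Regular local rings are pseudo-rational \cite{LT}, so $J_{Y_1}=J_Y$.
\end{proof}

There is always a blowup $Y\to X$ which is regular over $X\otimes\bQ$ \cite{Hir,Tem}.

\subsection{Vanishing theorems}

\begin{theorem}\label{thm.bhatt}
Let $(R,\fm)$ be an excellent local domain of dimension $d$ and residue characteristic $p>0$. Let $Y\to\Spec R$ be proper and surjective, with $Y$ integral.
\begin{enumerate}
\item $H^i_\fm(R^+)=0$ for $i<d$. A system of parameters, starting with a power of $p$ if $p\ne0$ in $R$, is a regular sequence on $R^+$.
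\item $H^0(Y^+,\cO)=R^+$, and $p$ acts bijectively on $H^i(Y^+,\cO)$ for $i>0$.
\item If $p\neq0$ in $R$ and $\cL$ is big and semiample on $Y$, then $H^i_\fm(Y^+,\cL^{-1})=0$ for $i<\dim Y$.
\end{enumerate}
\end{theorem}

In mixed characteristic, (a) and (b) are \cite[Theorems 1.1, 5.1 and 3.1]{Bha20} and (c) is \cite[Proposition 3.6]{BMP23}. In characteristic $p$, see \cite{HH} for (a) and \cite{Bha12} for (b).

For $R$ of residue characteristic $p$, part (b) gives
\begin{equation}\label{eq.plus}
N(R)=\ker\big(H^d_\fm(R)\to H^d_\fm(R^+)\big).
\end{equation}
By (a), for a system of parameters $\ux$ we have $[a/\ux]\in N(R)$ if and only if $a\in(\ux)R^+$. Applying this to the socle shows that $N(R)=0$ if $R$ is regular. If $S$ is a finite extension domain of $R$, we write $N(S)=\bigoplus_\fs N(S_\fs)\subseteq H^d_\fm(S)$, with $\fs$ running over the maximal ideals. By \eqref{eq.plus}, the preimage of $N(S)$ in $H^d_\fm(R)$ is $N(R)$.

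\section{A transformation rule for regular maps}

Let $(R,\fm,k)\to(R',\fm',k')$ be a regular local homomorphism of normal local domains of dimensions $c$ and $c+e$. We take $\omega^\bullet_{R'}=\omega^\bullet_R\otimes R'$. Let $\ut=t_1,\dots,t_e$ lift a regular system of parameters of $R'/\fm R'$, and put $W=H^e_{(\ut)}(R')$. Then $W$ is flat over $R$, and $H^{c+e}_{\fm'}(R')=H^c_\fm(R)\otimes_RW$. For an $\fm$-power torsion module $M$, the module $M\otimes_RW=H^e_{\fm'}(M\otimes_RR')$ does not depend on $\ut$. Its socle is $\operatorname{soc}(M)\otimes_k k'\cdot[1/\ut]$.

\begin{proposition}\label{prop.regular}
We have $N(R')=N(R)\otimes_RW$. If a normal alteration $Y$ is sufficient for $R$, then each component $Y'$ of $Y\otimes_RR'$ is sufficient for $R'$, and $J_{Y'}=J_Y\otimes_RR'$.
\end{proposition}
\begin{proof}
By flat base change, $N_Y(R)\otimes W$ is the annihilator of $J_Y\otimes R'$ and is contained in $N_{Y'}(R')$. So the second assertion follows from the first, and it remains to prove $N(R')\subseteq N(R)\otimes W$. In residue characteristic zero this follows from Lemma \ref{lem.zero}, since a resolution of $R$ pulls back to one of $R'$.

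Suppose that the inclusion fails in residue characteristic $p$. Put $M=H^c_\fm(R)/N(R)$. Then $N(R')$ meets the socle of $M\otimes W$ nontrivially. Thus there are classes $[a_i/\ux]$ which give linearly independent elements of $\operatorname{soc}(M)$, and $\lambda_i\in R'$ with $\lambda_1=1$, such that
\begin{equation}\label{eq.relation}
\textstyle\sum_i\lambda_ia_i\in(\ux,\ut)R'^+.
\end{equation}

We first reduce to the case that $R'$ is essentially smooth over $R$ and $k'/k$ is finite. By Popescu's theorem \cite{Pop}, $R'$ is a filtered colimit of smooth $R$-algebras $C$. The relation \eqref{eq.relation} holds in a finite extension of $R'$, so it descends to a finite surjective cover of some $\Spec C$. At the prime of $C$ below $\fm'$, the sequence $\ut$ is part of a regular system of parameters of $C/\fm C$. After shrinking around that prime, $C$ is a domain and the same is true at every point of $V(\fm,\ut)$. Localize $C$ at a closed point of $V(\fm,\ut)$, and extend $\ut$ to a regular system of parameters of the fiber there. Then \eqref{eq.relation} still holds, so the inclusion fails for this local ring.

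Next we reduce to $k'=k$. Choose a normal finite extension $S$ of $R$ whose residue fields at maximal ideals contain a normal closure of $k'/k$. The module $M\otimes_RW$ injects into $(H^c_\fm(S)/N(S))\otimes_RW$, which decomposes according to the maximal ideals of $S\otimes_RR'$. Hence the inclusion fails for the local homomorphism at one of these maximal ideals. Its residue field extension is trivial.

When $k'=k$, we may take \eqref{eq.relation} in the form $a\in(\ux,\ut)R'^+$ with $a\in R$ and $[a/\ux]\notin N(R)$. The ring $R'/(\ut)$ is a localization of an \'etale $R$-algebra. It therefore maps to the localization of $R^+$ at any maximal ideal, since that ring is strictly henselian. This map extends to $R'^+$, because the target is an absolutely integrally closed domain. Thus $a\in(\ux)R^+$, a contradiction.
\end{proof}

In particular $N(R)=N(\widehat R)$ for normal $R$.

\section{Local cohomology via fibrations by curves}

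For a complete regular local ring $(B,\fb)$ of dimension $e\geq1$ and residue characteristic $p$, put
\[
P=B[t]_{\fn},\quad \fn=(\fb,t),\qquad P'=B[t]_{\fb B[t]}.
\]
The following form of partial algebraization is due to Gabber \cite[Expos\'es IV and V]{ILO}. We recall how it is obtained.

\begin{lemma}\label{lem.algebraize}
Let $R$ be a complete local domain of dimension $d\ge2$ and residue characteristic $p$. There are a normal finite extension domain $R_1$ of $R$, and a power series ring $B$ of dimension $d-1$ over a field or a complete discrete valuation ring, with the following properties.
\begin{enumerate}
\item $R_1$ is a finite extension of $A=B[[t]]$, \'etale over $A[1/g]$ for a distinguished polynomial $g\in B[t]$ of positive degree.
\item $R_1=\widehat{S_\fs}$ for a normal finite extension domain $S$ of $P$ and a maximal ideal $\fs$ of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
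We use the Cohen--Gabber theorems \cite[Expos\'e IV, 2.1.1 and 4.2.2]{ILO}. In characteristic $p$, the normalization $R_1$ is finite and generically \'etale over a power series ring $A$ over a field. In mixed characteristic, some $R_1$ is finite over $A=V[[x_2,\dots,x_d]]$, with $V$ a complete discrete valuation ring, and is \'etale over the generic point of the special fiber. A change of variables and Weierstrass preparation give (a).

The henselization $P^h$ is henselian along $g$, and its $g$-adic completion is $A$. Finite $A$-algebras that are \'etale outside $V(g)$ descend to $P^h$ \cite[Th\'eor\`eme 5]{Elk}. So $R_1$ is the completion of a finite algebra over a local \'etale neighborhood of $P$. That algebra is a normal local domain by faithful flatness, and Zariski's main theorem gives (b).
\end{proof}

The only prime of $P[1/t]$ containing $\fb$ is $\fb P[1/t]$. Hence, for a complex $C$ of $P$-modules, there is a natural connecting map
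\[
\partial\colon H^e_\fb(C\otimes_PP')=H^e_\fb(C[1/t])\longrightarrow H^{e+1}_\fn(C).
\]

\begin{proposition}\label{prop.section}
\leavevmode
\begin{enumerate}
\item There is a $B^+$-linear map $\rho\colon H^{e+1}_\fn(P^+)\to H^e_\fb(P'^+)$ with $\partial\rho=\mathrm{id}$.
\item Let $S\subseteq P^+$ be normal and finite over $P$, and let $n\ge1$. There is a normal finite extension $S_1\subseteq P^+$ of $S$ with the following property. If $\eta\in H^{e+1}_\fn(S)$ and $p^n\eta=0$, then some $\beta\in H^e_\fb(S_1\otimes_PP')$ maps to $\rho(\eta)$ and satisfies $\partial\beta=\eta$ in $H^{e+1}_\fn(S_1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The complement of $\{t=0\}$ in $\bP^1_B$ is $\Spec B[t^{-1}]$. By Theorem \ref{thm.bhatt}(b), we have $\RG_\fb\RG((\bP^1_B)^+,\cO)=\RG_\fb(B^+)$. So the localization triangle reads
\[
\RG_\fn(P^+)\longrightarrow\RG_\fb(B^+)\longrightarrow\RG_\fb(B[t^{-1}]^+)\xrightarrow{\ +1\ }.
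\]
The $B^+$-algebra map $B^+[t^{-1}]\to B^+$ with $t^{-1}\mapsto0$ extends to a map $\ev\colon B[t^{-1}]^+\to B^+$. Let $\mathfrak P$ be its kernel. Then $B[t^{-1}]^+=B^+\oplus\mathfrak P$, so the connecting map restricts to an isomorphism $H^e_\fb(\mathfrak P)\cong H^{e+1}_\fn(P^+)$. This isomorphism is the composite of $H^e_\fb(\mathfrak P)\to H^e_\fb(P'^+)$ with $\partial$. Define $\rho$ to be its inverse followed by the map to $H^e_\fb(P'^+)$.

(b) Let $S_0$, $S_\infty$ and $S_{0\infty}$ be the integral closures of $B[t]$, $B[t^{-1}]$ and $B[t^{\pm1}]$ in $\Frac S$. The quotient $S_{0\infty}/(S_0+S_\infty)$ is $H^1(\cO)$ of a finite cover of $\bP^1_B$, so it is a finite $B$-module. Since $H^1((\bP^1_B)^+,\cO)$ is $p$-divisible, there is a finite extension $S'$ of $S$ with
\[
S_{0\infty}\subseteq S'_0+S'_\infty+p^nS'_{0\infty}.
\]
The ring $\ev(S'_\infty)$ is finite over $B$. Choose $S_1$ containing it and $S'$.

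As $p^n\eta=0$, we can write $\eta=\partial[w/\ux]$, where $w\in S_{0\infty}$ and $\ux$ is a system of parameters of $B$ with $p^n\in(\ux)$. In mixed characteristic this uses that $\eta$ comes from $H^e_\fn(S/p^n)$. Write $w=w_0+w_\infty+p^nw'$ as above, and set $\beta=[(w_\infty-\ev(w_\infty))/\ux]$. Then $\partial\beta=\eta$, because $w_0$ and $\ev(w_\infty)$ lie in $S_1$. The numerator of $\beta$ lies in $\mathfrak P$, so $\beta$ maps to $\rho(\eta)$.
\end{proof}

\section{Removing perturbations}

We use the following facts from \cite[Section 2.1]{CS}. Perfectoid rings are reduced. They are stable under $p$-completed tensor products, under $p$-completed quotients by compatible systems of $p$-power roots, and under completion along finitely generated ideals containing $p$. The $p$-completion of an absolutely integrally closed domain is perfectoid.

We also need almost purity \cite[Theorem 10.9]{BS}. Let $A_\infty$ be perfectoid, let $g\in A_\infty$, and let $I$ be the kernel of the surjection $A_\infty\to(A_\infty/g)_{\mathrm{perfd}}$. Consider a finite, finitely presented $A_\infty$-algebra with an action of a finite group $G$, which is $G$-Galois after inverting $g$. Then it has a universal map to a perfectoid ring $T_\infty$, and the cones of
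\begin{equation}\label{eq.galois}
A_\infty\to\RG(G,T_\infty),\qquad T_\infty\widehat\otimes^{\mathbf L}_{A_\infty}T_\infty\to\textstyle\prod_GT_\infty
\end{equation}
have cohomology annihilated by $I$.

The next lemma is a variant of the comparison between perfectoidizations and big Cohen--Macaulay algebras in \cite{CLM}. We prove it since our residue fields are arbitrary.

\begin{lemma}\label{lem.purity}
Let $A=V[[x_2,\dots,x_d]]$, with $V$ a complete discrete valuation ring of mixed characteristic, and let $\fq$ be an $\fm_A$-primary ideal. Let $T$ be a finite $A$-algebra with an action of a finite group $G$, which is $G$-Galois after inverting $0\ne g\in A$. Let $\cB$ be an $\fm_A$-adically complete perfectoid $T$-algebra. Assume that some system of parameters of $A$ is a regular sequence on $\cB$, and that every element of $A$ has compatible $p$-power roots in $\cB$. Let $\fc\subseteq\cB$ be an ideal, no power of which lies in $\fm_A\cB$.

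If $a\in T$ satisfies $\fc\,\sigma(a)\subseteq\fq\cB$ for all $\sigma\in G$, then $g^{1/q}\psi(a)\in\fq A^+$ for all $q$ and all $A$-algebra maps $\psi\colon T\to A^+$.
\end{lemma}
\begin{proof}
Let $\varpi$ be a uniformizer of $V$, and lift a $p$-basis of its residue field to $V$. Adjoining $q$-th roots of $\varpi$, of the $x_i$, and of finitely many of these lifts gives a regular local ring $A'$, finite over $A$. Let $A_\infty$ be the $\fm_A$-adic completion of the colimit of the rings $A'$. It is perfectoid, and a choice of roots gives a map $A_\infty\to\cB$. The ring $\cB$ is a balanced big Cohen--Macaulay algebra over each $A'$ \cite[Corollary 8.5.3]{BH}, and hence is flat over $A'$.

We claim that if $w\in A_\infty$ and $\fc w\subseteq\fq\cB$, then $w\in\fq A_\infty$. Modulo $\fq A_\infty$, we may assume that $w$ lies in some $A'$. By flatness $\fc\subseteq(\fq A':w)\cB$. A proper ideal of $A'$ has a power inside $\fm_AA'$, so $(\fq A':w)=A'$. This proves the claim.

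Let $T_\infty$ be the perfectoidization of $T\otimes_AA_\infty$; it maps to $\cB$. Fix $p^n\in\fq$ and $j,j'\in I$. The second map in \eqref{eq.galois} provides finitely many $u_i,v_i\in T_\infty$ with $\sum_i\sigma(u_i)v_i\equiv j\delta_{\sigma,1}\pmod{p^n}$ for all $\sigma$. By the first map, $j'\sum_\sigma\sigma(au_i)$ is the image of some $w_i\in A_\infty$. The hypothesis gives $\fc w_i\subseteq\fq\cB$, so $w_i\in\fq A_\infty$. Since $jj'a\equiv\sum_iw_iv_i\pmod{p^n}$, we get $I^2a\subseteq\fq T_\infty$.

Let $\widehat{A^+}$ be the $\fm_A$-adic completion. Extend $\psi$ to a map $T_\infty\to\widehat{A^+}$. The $p$-completion of $\widehat{A^+}/I\widehat{A^+}$ is perfectoid, hence reduced, and $g$ vanishes in it. So $g^{1/q}\in(I,p^n)\widehat{A^+}$. Therefore $g^{2/q}\psi(a)\in\fq\widehat{A^+}\cap A^+=\fq A^+$ for all $q$.
\end{proof}

\begin{theorem}\label{thm.perturb}
Let $(R,\fm)$ be a normal excellent local domain with a dualizing complex, of dimension $d$ and residue characteristic $p$. Let $\eta\in H^d_\fm(R)$ and $0\ne c\in R$. If $c^{1/q}\eta=0$ in $H^d_\fm(R^+)$ for all $q$, then $\eta\in N(R)$.
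\end{theorem}
\begin{proof}
Suppose first that $R$ has characteristic $p$, and write $\eta=[a/\ux]$. Then $ca^q$ lies in $(\ux)^{[q]}R^+$ for all $q$. Multiplying by a test element shows that $a$ is in the tight closure of $(\ux)$. This closure is $(\ux)R^+\cap R$ by Smith's theorem \cite{Smi}.

In mixed characteristic we use induction on $d$. A valuation centered on $\fm$ shows that $c^{1/q}\notin\fm R^+$ for large $q$. This settles the case $d=1$, where $R$ is regular. Let $d\ge2$. By Proposition \ref{prop.regular} we may complete $R$, and then replace it by the ring $R_1=\widehat{S_\fs}$ of Lemma \ref{lem.algebraize}. We keep the notation of that lemma.

We first move the perturbation into $B$. Replacing $c$ by a multiple, assume $c\in A$. Write $\eta=[a/\ux]$ with $\ux$ in $A$. Apply Lemma \ref{lem.purity} with $T$ the normalization of $A$ in the Galois closure of $\Frac R$, with $\cB=\widehat{A^+}$, and with $\fc=(c^{1/p^\infty})$. Its hypothesis holds for every conjugate of $a$, because the ideals $(\ux)A^+$ and $(c^{1/p^\infty})A^+$ are Galois stable. We find that $g^{1/q}\eta=0$ in $H^d_\fm(R^+)$ for all $q$.

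The ring $R$ is also finite over the power series ring $B[[g]]$. Let $L$ be the Galois closure of this extension of fraction fields. The prime $(g)$ has residue field $\Frac B$, of characteristic zero, so $L$ is tamely ramified there, say with index $r$. Choose $u\in R^+$ with $u^r=g$. By Abhyankar's lemma, the normalization of $B[[u]]$ in $L(u)$ is \'etale over the prime $(u)$. It is therefore Galois after inverting some $g_1\in B[[u]]$ with nonzero constant term $b\in B$. Applying Lemma \ref{lem.purity} over $B[[u]]$ gives $g_1^{1/q}\eta=0$ for all $q$.

The $p$-completion of $R^+/(g^{1/p^\infty},g_1^{1/p^\infty})$ is reduced, so $u$, $b$ and $b^{1/q}$ vanish in it. Hence $b^{1/q}\in(g^{1/p^\infty},g_1^{1/p^\infty},p^n)R^+$ for every $n$. As a power of $p$ annihilates $\eta$, we get $b^{1/q}\eta=0$ in $H^d_\fm(R^+)$ for all $q$.

Now regard $\eta$ as an element of the summand $H^d_\fs(S_\fs)$ of $H^d_\fn(S)$. The completed local rings of the normalization of $S_\fs[b^{1/q}]$ are finite extension domains of $R$. Proposition \ref{prop.regular}, applied to these completions, shows that $b^{1/q}\eta=0$ already in $H^d_\fn(P^+)$. Since $\rho$ is $B^+$-linear, every $b^{1/q}$ annihilates $\rho(\eta)\in H^{d-1}_\fb(P'^+)$. This class comes from a normal finite extension of $P'$, which has dimension $d-1$. By induction $\rho(\eta)=0$, so $\eta=\partial\rho(\eta)=0$ in $H^d_\fn(P^+)$. Thus $\eta\in N(S_\fs)=N(R)$.
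\end{proof}

\section{Spreading out from points of positive characteristic}

\begin{proposition}\label{prop.spreadp}
Let $R$ be a normal excellent domain with a dualizing complex, and let $\fp$ be a prime of residue characteristic $p>0$. If $Y$ is sufficient at $\fp$, then it is sufficient at every point of a nonempty open subset of $V(\fp)$.
\end{proposition}
\begin{proof}
Put $Z=\Spec R/\fp$ and $c=\dim R_\fp$. We freely invert elements outside $\fp$.

\emph{Step 1: a dual basis.} Let $\sigma_1,\dots,\sigma_l$ minimally generate $(J_Y)_\fp$, and let $w$ generate the socle of $H^c_\fp(\omega^\bullet_{R_\fp})$. By duality there are classes $\eta_i=[a_i/\ux]\in H^c_\fp(R_\fp)$ with $\sigma_j\eta_i=\delta_{ij}w$. They give a basis of the socle of $H^c_\fp(R_\fp)/N(R_\fp)$. If $p\ne0$ in $R$, we take $x_1$ to be a power of $p$.

After shrinking, all of these elements are defined over $R$, the $\sigma_j$ generate $J_Y$, we have $\sqrt{(\ux)}=\fp$, and $Z$ is regular. We may also assume that $\mathbf R\!\Hom(R/\fp,\omega_R^\bullet)$ is free over $R/\fp$ on the generator $w$ in degree $c$, and that $\sigma_j\eta_i=\delta_{ij}w$ in $H^c_{(\ux)}(\omega^\bullet_R)$.

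For $y\in Z$, let $\ut_y$ lift a regular system of parameters of $\cO_{Z,y}$. The cup product $w\cup[1/\ut_y]$ generates the socle of the top local cohomology of $\omega^\bullet_{R_y}$. So the classes $[a_i/(\ux,\ut_y)]$ are dual to the $\sigma_j$ at $y$. They therefore form a basis of the socle of the top local cohomology of $R_y$ modulo $N_Y(R_y)$. If $Y$ is not sufficient at $y$, we conclude that
\begin{equation}\label{eq.bad}
\textstyle\sum_i\lambda_{i,y}a_i\in(\ux,\ut_y)R_y^+
\end{equation}
for some $\lambda_{i,y}\in R_y$, one of which is a unit.

Suppose that the set $\Sigma$ of such $y$ is dense in $Z$. Choose an ultrafilter $\cU$ on $\Sigma$ containing $\Sigma\cap U$ for every nonempty open $U\subseteq Z$. Statements about $y$ below are meant for $\cU$-almost all $y$. Since $\dim Z<\infty$, the number $e=\dim\cO_{Z,y}$ is constant.

\emph{Step 2: a regular limit.} Let $\Pi=\prod_\cU\widehat{R_y}$ be the ultraproduct. It is an $R_\fp$-algebra containing $\ut=(\ut_y)$ and $\lambda_i=(\lambda_{i,y})$, and it is local with maximal ideal $(\fp,\ut)$. Its completion $R'$ is therefore a complete Noetherian local ring. We claim that $R_\fp\to R'$ is regular.

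The sequence $\ut_y^m$ of $m$-th powers is regular on $\widehat{R_y}/\fp\widehat{R_y}$, so $\Tor_1^R(R/\fp,\widehat{R_y}/(\ut_y^m))=0$. Ultraproducts commute with $\Tor$ against finite $R$-modules, so the same holds for $\Pi/(\ut^m)$. By the local criterion \cite[Theorem 22.3]{Mat}, the ring $\Pi/(\fp^n,\ut^m)=R'/(\fp^n,\ut^m)$ is flat over $R_\fp/\fp^nR_\fp$ for all $n$. Hence $R'/(\ut^m)$ is flat over $R_\fp$ for all $m$, and so is $R'$.

The ring $R'/\fp R'$ has the Hilbert function of $\cO_{Z,y}$. So it is regular of dimension $e$, with parameters $\ut$. Let $k'/k(\fp)$ be finite and purely inseparable, and let $Z'$ be the normalization of $Z$ in $k'$. By excellence, over a nonempty open subset of $Z$ the scheme $Z'$ is regular, and finite and free over $Z$. There the maximal ideal of $\cO_{Z,y}\otimes\cO_{Z'}$ is generated by $e$ elements. The same then holds for the $e$-dimensional ring $(R'/\fp R')\otimes_{k(\fp)}k'$. Thus the closed fiber is geometrically regular, and $R_\fp\to R'$ is formally smooth. As $R_\fp$ is excellent, the map is regular by Andr\'e's theorem \cite{And}. In particular, $R'$ is a normal domain of dimension $c+e$.

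Put $\fq=(\ux,\ut)$ and $a=\sum_i\lambda_ia_i\in R'$. Some $\lambda_i$ is a unit, so Proposition \ref{prop.regular} gives
\begin{equation}\label{eq.notin}
a\notin\fq R'^+.
\end{equation}

\emph{Step 3: the contradiction.} Let $\cB$ be the $\fq$-adic completion of $\prod_\cU(\widehat{R_y})^+$. By Theorem \ref{thm.bhatt}(a), the sequence $\ux,\ut$ is regular on this ultraproduct, and hence on $\cB$ \cite[Theorem 8.5.1]{BH}. So $\cB$ is a big Cohen--Macaulay $R'$-algebra, and $a\in\fq\cB$ by \eqref{eq.bad}. In characteristic $p$, this puts $a$ in the tight closure of $\fq$ \cite[Theorem 11.1]{Hoc94}. That closure lies in $\fq R'^+$ by \cite{Smi}, contradicting \eqref{eq.notin}.

Assume now that $R$ has mixed characteristic. Then $\cB$ is perfectoid, since the ultraproduct is an absolutely integrally closed domain. Choose Cohen rings $V_y\subseteq\widehat{R_y}$ and put $A_y=V_y[[x_2,\dots,x_c,\ut_y]]$. The completed ultraproduct of the $A_y$ is a ring $A=V[[x_2,\dots,x_c,\ut]]$, with $V$ a Cohen ring, and $R'$ is a finite extension of $A$. By completeness, the products $\prod_y\widehat{R_y}$ and $\prod_yA_y$ surject onto $R'$ and $A$. In particular, elements of $A$ have compatible $p$-power roots in $\cB$.

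Let $r$ be the rank of $R'$ over $A$. We check that $\widehat{R_y}$ has rank at most $r$ over $A_y$. Choose $\theta_1,\dots,\theta_r\in R'$ and $0\ne h\in A$ with $hR'\subseteq\sum A\theta_i$, and choose $m$ with $h\notin\fm_A^m$. Take representatives $\theta_{i,y}$ and $h_y$, and put $M_y=\widehat{R_y}/\sum A_y\theta_{i,y}$. Then $h_yM_y\subseteq\fm_{A_y}^mM_y$. If $M_y$ were faithful, then $h_y$ would be integral over the integrally closed ideal $\fm_{A_y}^m$, contrary to the choice of $m$. So $M_y$ is torsion, as required.

Adding to $a$ a suitable integer multiple of $x_1\theta$, with $\theta\in R'$ a primitive element, we may assume that $a$ generates $\Frac R'$ over $\Frac A$. This preserves \eqref{eq.notin}, and $a$ still has representatives $a_y\in\widehat{R_y}\cap(\ux,\ut_y)(\widehat{R_y})^+$. The characteristic polynomials of the $a_y$ over $A_y$ define a monic polynomial $f$ over $A$, of degree at most $r$, with $f(a)=0$. So $f$ is the minimal polynomial of $a$, and its discriminant $g$ is nonzero.

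All conjugates of $a_y$ over $A_y$ lie in $(\ux,\ut_y)(\widehat{R_y})^+$. Hence $f$ factors over $\cB$ into linear factors whose roots lie in $\fq\cB$. This factorization makes $\cB$ an algebra over the universal splitting algebra $T$ of $f$, which is Galois over $A[1/g]$ with group the symmetric group. Lemma \ref{lem.purity} with $\fc=\cB$ gives $g^{1/q}a\in\fq R'^+$ for all $q$. Theorem \ref{thm.perturb} now contradicts \eqref{eq.notin}.
\end{proof}

\section{Points of characteristic zero via adjunction}

\subsection{Reduction to exceptional divisors}\label{ss.setup}
Let $R$ be a normal excellent domain with a dualizing complex, and let $\fp\ne0$ be a prime of residue characteristic zero. Choose a nonzero ideal $\fa\subseteq\fp R_\fp$ whose zero set contains the singular locus. Take a log resolution of $\fa\fp$ which is a blowup with center supported in $V(\fa)$. Extend it to a blowup of $\Spec R$ on which $\fp$ becomes invertible. Then blow up the closures of the components of the fiber over $\fp$, and normalize. The result is a projective birational map $Y\to\Spec R$ with these properties:
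\begin{itemize}
\item $Y$ is normal, $Y_\fp:=Y\otimes_RR_\fp$ is regular, and $\fp\cO_Y=\cO_Y(-G)$ with $G$ Cartier;
\item each component of $G|_{Y_\fp}$ extends to an effective Cartier divisor on $Y$;
\item there is a Cartier divisor $H\ge0$ with $-H$ ample, such that $H+G$ has simple normal crossings support on $Y_\fp$.
\end{itemize}
The module $\bigoplus_mH^0(Y,\omega_Y(-mG))$ is finite over the Rees algebra of $\fp$. So we can fix $m\geq 1$ with
\begin{equation}\label{eq.deep}
H^0(Y,\omega_Y(-mG))\subseteq\fp J_Y.
\end{equation}

Perturb a small multiple of $H$ along the components of $G|_{Y_\fp}$, using general coefficients. This gives a $\bQ$-Cartier divisor $D_0\ge0$ with $-D_0$ ample and $\lfloor D_0\rfloor=0$, such that for each $s\in(0,m]$ at most one component of $G|_{Y_\fp}$ has an integer coefficient in $D_0+sG$. Let $s_1<\dots<s_l$ be the values at which there is such a component, and let $E_j\subseteq Y$ be its closure. Put
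\[
D_j=D_0+s_jG,\qquad L_j=\cO_Y(\lfloor D_j\rfloor),\qquad L_j'=\cO_Y(\lfloor D_j\rfloor-E_j),\qquad Q_j=L_j/L_j',
\]
and put $L_0=\cO_Y$ and $L'_{l+1}=\cO_Y(mG)$. The inclusions $L_j\subseteq L'_{j+1}$ are equalities on $Y_\fp$. Fix $z_0\in R\setminus\fp$ with $z_0L'_{j+1}\subseteq L_j$ for $0\le j\le l$.

Choose an integral closed subscheme $E_j^+\subseteq Y^+$ lying over $E_j$, with ideal sheaf $I_j$. It is an absolute integral closure of $E_j$. The divisor $D_j$ is Cartier on $Y^+$, and there is a map of exact sequences
\begin{equation}\label{eq.adjunction}
\begin{array}{ccccccccc}
0&\to&L_j'&\to&L_j&\to&Q_j&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&I_j(D_j)&\to&\cO_{Y^+}(D_j)&\to&\cO_{E_j^+}(D_j)&\to&0.
\end{array}
\end{equation}
The following is an iterated, dual form of the lifting argument of \cite[Section 7]{BMP23}.

\begin{lemma}\label{lem.adjunction}
Localize at a prime $\fm\supseteq\fp$ of positive residue characteristic and height $d$. Suppose that $z\in R$ annihilates the kernels of all the maps
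\[
\varphi_j\colon H^{d-1}_\fm(E_j,Q_j)\to H^{d-1}_\fm(E_j^+,\cO(D_j)).
\]
Then $z^lz_0^{l+1}J_Y\widehat{R_\fm}\subseteq\widehat\tau(R_\fm)+\fp J_Y\widehat{R_\fm}$.
\end{lemma}
\begin{proof}
Let $\eta\in H^d_\fm(Y,\cO_Y)$ vanish in $H^d_\fm(Y^+,\cO)$. Suppose that it also vanishes in $H^d_\fm(Y,L_j)$. Its image in $H^d_\fm(Y,L_j')$ is then the boundary of some $\zeta\in H^{d-1}_\fm(E_j,Q_j)$. The divisor $D_j$ is effective and contains $E_j$, so $\cO_{Y^+}\subseteq I_j(D_j)$. Hence $\eta$ vanishes in $H^d_\fm(Y^+,I_j(D_j))$. The boundary map of the lower row of \eqref{eq.adjunction} is injective, because $H^{d-1}_\fm(Y^+,\cO(D_j))=0$ by Theorem \ref{thm.bhatt}(c). So $\varphi_j(\zeta)=0$ and $z\zeta=0$. Thus $z\eta$ vanishes in $H^d_\fm(Y,L_j')$, and $z_0z\eta$ vanishes in $H^d_\fm(Y,L_{j-1})$.

By descending induction on $j$, the element $z^lz_0^{l+1}$ annihilates every $\eta$ that vanishes in both $H^d_\fm(Y^+,\cO)$ and $H^d_\fm(Y,\cO(mG))$. The module of such $\eta$ is Matlis dual to the quotient of $J_Y\widehat{R_\fm}$ by $\widehat\tau(R_\fm)+H^0(Y,\omega_Y(-mG))\widehat{R_\fm}$. Now use \eqref{eq.deep}.
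\end{proof}

On $Y_\fp$, the scheme $E_j$ is smooth and projective over $k(\fp)$, and $Q_j$ is a line bundle. There $D_j|_{E_j}=Q_j+\Theta_j$, where $\Theta_j$ has simple normal crossings support and coefficients in $[0,1)$.

\subsection{The generic fiber of a complete local ring}
We use the following consequence of \cite[Theorem B(a)]{BMP24}, taken with $\Delta=-K_X$. Let $T$ be a normal domain, flat and of finite type over a discrete valuation ring of mixed characteristic. Let $W\to\Spec T$ be proper and birational with $W[1/p]$ regular. Then there is an integer $\nu$ such that
\begin{equation}\label{eq.BMP}
p^\nu J_W\subseteq J_{W'}\quad\text{for every alteration }W'\to\Spec T.
\end{equation}
Indeed, the coherent test module of \cite{BMP24} lies in every $J_{W'}$, and it becomes the multiplier module $J_W[1/p]$ after inverting $p$.

\begin{proposition}\label{prop.generic}
Let $(R,\fm)$ be a complete normal local domain of mixed characteristic and dimension $d\ge2$. If $Y_0$ is an alteration with $Y_0[1/p]$ regular, then $p^\nu J_{Y_0}\subseteq\widehat\tau(R)$ for some $\nu$.
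\end{proposition}
\begin{proof}
It suffices to show $(J_{Y_0})_\fp=\widehat\tau(R)_\fp$ for each prime $\fp$ that is maximal in $R[1/p]$. Construct $Y$ as in \S\ref{ss.setup}. Then $(J_Y)_\fp=(J_{Y_0})_\fp$ by Lemma \ref{lem.zero}. By Lemma \ref{lem.adjunction} and Nakayama's lemma, we need only show that a power of $p$ annihilates each $\ker\varphi_j$. We drop the index $j$.

The domain $R/\fp$ has dimension one, so it is finite over a Cohen ring $V$. Thus $E$ is flat and projective over $V$, of relative dimension $n=d-2$. Let $E''\to E[1/p]$ be a Kawamata cover: it is finite, $E''$ is smooth, and $\Theta$ pulls back to an integral divisor. Choose a normal projective alteration $E'\to E$ on which $\cO(D)$ descends to a line bundle $\cL^{-1}$, together with the map from $Q$. We may assume that $\cL$ is big and semiample, and that $E'[1/p]$ is smooth and dominates $E''$. It suffices to show that a power of $p$ annihilates the kernel of each of the maps
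\[
H^{n+1}_\fm(E,Q)\longrightarrow H^{n+1}_\fm(E',\cL^{-1})\longrightarrow H^{n+1}_\fm(E'^+,\cL^{-1}).
\]

The first map is obtained from $H^n(E,Q)\to H^n(E',\cL^{-1})$ by tensoring with $V[1/p]/V$. So it is enough that this map of finite $V$-modules be injective after inverting $p$. Pullback to $E''$ is split by the normalized trace, since $\lfloor\Theta\rfloor=0$. Pullback from $E''$ to $E'[1/p]$ is split because both are smooth of characteristic zero.

For the second map, let $W=\Spec_{E'}\bigoplus_{i\ge0}\cL^i$ and $T=\bigoplus_{i\ge0}H^0(E',\cL^i)$. Then $T$ is normal and of finite type over $V$, the map $W\to\Spec T$ is proper and birational, and $W[1/p]$ is regular. Moreover $J_W=\bigoplus_{i\ge1}H^0(E',\omega_{E'}\otimes\cL^i)$. For a finite cover $F\to E'$, apply \eqref{eq.BMP} to $W'=W\times_{E'}F$ and take the part of degree one. We find that a power of $p$, independent of $F$, annihilates the cokernel of
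\[
H^0(F,\omega_F\otimes\cL)\to H^0(E',\omega_{E'}\otimes\cL).
\]
Dualizing and taking the colimit over $F$ completes the proof.
\end{proof}

\subsection{Large residue characteristics}
We recall Hara's theorem \cite[Sections 3 and 4]{Har}; see also \cite{MeS}. Let $\Lambda$ be a finitely generated domain containing $\bZ$, and let $E$ be smooth and projective over $\Lambda$, of relative dimension $n$. Let $Q$ be a line bundle, and let $\Theta$ be a $\bQ$-divisor with relative simple normal crossings support and coefficients in $[0,1)$. Assume that $-(Q+\Theta)$ is ample. Then, after inverting a nonzero element of $\Lambda$, the Frobenius maps
\begin{equation}\label{eq.hara}
H^n(F,Q)\longrightarrow H^n(F,Q^q(\lfloor q\Theta\rfloor))
\end{equation}
are injective for all closed fibers $F$ and all $q$. For fixed $q$, injectivity on geometric fibers is a constructible condition on the Jacobson scheme $\Spec\Lambda/p$. It therefore holds on all geometric fibers of positive characteristic.

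For a component $F$ of such a geometric fiber, it follows that
\begin{equation}\label{eq.haraplus}
H^n(F,Q)\longrightarrow H^n(F^+,Q(\Theta))\quad\text{is injective.}
\end{equation}
To see this, let $\mu\colon F'\to F$ be a normal finite cover with $\mu^*\Theta$ Cartier. The traces
\[
\mu_*\omega_{F'}(-q\mu^*\Theta)\otimes Q^{-q}\to\omega_F(-\lfloor q\Theta\rfloor)\otimes Q^{-q}
\]
are surjective by \cite[Proposition 4.1]{BST}, since $\Theta$ has simple normal crossings support. They are twists of finitely many surjections by powers of one ample line bundle. By Serre vanishing they are surjective on global sections for large $q$. Dually, the target of \eqref{eq.hara} injects into its counterpart on $F'$ for large $q$. Frobenius commutes with $\mu^*$, so \eqref{eq.haraplus} follows.

\begin{proposition}\label{prop.spread0}
Let $R$ be a normal excellent domain with a dualizing complex, and let $\fp$ be a prime of residue characteristic zero. Some alteration is sufficient at every point of a nonempty open subset of $V(\fp)$.
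\end{proposition}
\begin{proof}
If $\fp=0$, the identity is sufficient on the regular locus. Otherwise take $Y$ as in \S\ref{ss.setup}, and invert an element outside $\fp$ to arrange the following. The element $z_0$ is a unit, and $Y$ and $Z=\Spec R/\fp$ are regular. Each $E_j$ is smooth over $Z$, of relative dimension $n=\dim R_\fp-1$. The support of $\Theta_j$ has relative simple normal crossings, and $H^n(E_j,Q_j)$ is free over $R/\fp$. These data descend to a finitely generated subring of $R/\fp$. So, shrinking again, we may assume \eqref{eq.haraplus} for all geometric fibers of positive characteristic.

By Lemma \ref{lem.zero}, $Y$ is sufficient at points of characteristic zero. Let $\fm\in Z$ have residue field $k$ of positive characteristic. By Lemma \ref{lem.adjunction} and Nakayama's lemma, it suffices to show that each $\varphi_j$ is injective at $\fm$. Drop $j$, localize at $\fm$, and let $\ut=t_1,\dots,t_e$ be a regular system of parameters of $\cO_{Z,\fm}$. Then $d-1=n+e$.

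The source of $\varphi$ is $H^e_\fm(H^n(E,Q))$. Its socle consists of the classes $\zeta/\ut$ with $\zeta\in H^n(E\otimes k,Q)$. Put $C=\RG(E^+,\cO(D))$. By Theorem \ref{thm.bhatt}(c), $H^i_\fm(C)=0$ for $i<n+e$. The Koszul complex on $\ut$ therefore identifies $H^n(C\otimes^{\mathbf L}_{\cO_{Z,\fm}}k)$ with the socle of $H^{n+e}_\fm(C)$. If $\varphi(\zeta/\ut)=0$, then $\zeta$ vanishes in $H^n(C\otimes^{\mathbf L}k)$. It then vanishes in $H^n(F^+,Q(\Theta))$ for each component $F$ of the geometric fiber, because $F^+\to E$ lifts to $E^+$. By \eqref{eq.haraplus}, $\zeta=0$.
\end{proof}

\section{Test ideals via a single alteration}

\begin{theorem}\label{thm.main}
Every integral excellent scheme with a dualizing complex has a sufficient alteration.
\end{theorem}

We write $\tau(\omega_X)=J_Y$ for any sufficient $Y$. The rest of the Main Theorem is contained in the first two corollaries below, where $(X,\Delta)$ is as in the introduction.

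\begin{corollary}\label{cor.pairs}
There is a normal alteration $Y$ with $J_Y(\Delta)=\tau(X;\Delta)$. It may be taken regular if $X$ is of finite type over an excellent scheme of dimension at most two. It may be taken finite and separable if $X$ has characteristic $p$.
\end{corollary}

\begin{corollary}\label{cor.properties}
Assertions \textup{(a)}, \textup{(b)} and \textup{(c)} of the Main Theorem hold. In \textup{(c)}, base change is along any regular morphism $X'\to X$ with $X'$ integral, excellent and of finite dimension.
\end{corollary}

\begin{corollary}\label{cor.splinter}
If $X$ is moreover a $\bQ$-Gorenstein $\bZ_{(p)}$-scheme, then the locus where $\cO_{X,x}$ is not a splinter is the closed set defined by $\tau(X;0)+p\cO_X$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We may assume that $X$ is normal, and we use induction on $d=\dim X$. If $d\le1$, then $X$ is regular and the identity is sufficient. Let $d\ge2$.

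\emph{Step 1: $X=\Spec R$ with $R$ complete local of residue characteristic $p$.} We first show that for each $n\geq1$ there is an alteration $Y_n$ with
\begin{equation}\label{eq.modpn}
J_{Y_n}\subseteq\widehat\tau(R)+p^n\omega_R.
\end{equation}
By duality, this means that $N_{Y_n}(R)$ contains every $\eta\in N(R)$ with $p^n\eta=0$.

Take $R_1=\widehat{S_\fs}$ as in Lemma \ref{lem.algebraize}, and $S_1$ as in Proposition \ref{prop.section}(b). The ring $S_1\otimes_PP'$ has dimension $d-1$. By induction there is an alteration $W\to\Spec S_1$ that is sufficient over it. Given $\eta$ as above, view it in $H^d_\fs(S_\fs)\subseteq H^d_\fn(S)$. It lies in $N(R_1)=N(S_\fs)$, so $\rho(\eta)=0$. The class $\beta$ of Proposition \ref{prop.section}(b) therefore vanishes in $H^{d-1}_\fb(P'^+)$, and hence in $H^{d-1}_\fb(\RG(W,\cO_W)\otimes_PP')$. Thus $\eta=\partial\beta$ vanishes in $H^d_\fn(W,\cO_W)$. A component of $W\otimes_SR_1$ that dominates $\Spec R_1$ serves as $Y_n$.

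In characteristic $p$, the alteration $Y_1$ is already sufficient. In mixed characteristic, Proposition \ref{prop.generic} gives $Y_0$ and $\nu$ with $p^\nu J_{Y_0}\subseteq\widehat\tau(R)\subseteq J_{Y_0}$. By the Artin--Rees lemma, $J_{Y_0}\cap p^n\omega_R\subseteq p^\nu J_{Y_0}$ for some $n$. If $Y$ dominates $Y_0$ and $Y_n$, then \eqref{eq.modpn} gives
\[
J_Y\subseteq\widehat\tau(R)+(J_{Y_0}\cap p^n\omega_R)=\widehat\tau(R).
\]

\emph{Step 2: $X=\Spec R$ with $R$ local.} In residue characteristic zero, use a resolution and Lemma \ref{lem.zero}. Otherwise, $\tau(\omega_{\widehat R})$ exists by Step 1, and it lies in $J_{Y'}\widehat R$ for every alteration $Y'$ of $X$. By induction, choose a normal $Y$ that is sufficient on the punctured spectrum. Proposition \ref{prop.regular}, applied at the nonmaximal primes of $\widehat R$, shows that $J_Y\widehat R/\tau(\omega_{\widehat R})$ has finite length. So the lengths of $J_Y/J_{Y'}$ are bounded as $Y'$ ranges over the alterations dominating $Y$. One for which the length is maximal is sufficient.

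\emph{Step 3: the general case.} By Step 2 and induction, each $x\in X$ has an alteration that is sufficient at $x$. By Propositions \ref{prop.spreadp} and \ref{prop.spread0}, it has one that is sufficient on a nonempty open subset of $\overline{\{x\}}$. Choose $Y$ for which the closure of the set of points where $Y$ is not sufficient is minimal. If this closed set had a generic point $x$, we could shrink it by dominating both $Y$ and the alteration attached to $x$. So it is empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.pairs}]
Put $\Gamma=K_X+\Delta$. By \cite[Lemma 4.5]{BST}, there is a normal finite separable cover $h\colon X_1\to X$ with $h^*\Gamma$ Cartier. For a normal alteration $Y$ of $X_1$ with trace image $J_{Y/X_1}\subseteq\omega_{X_1}$, the projection formula gives
\begin{equation}\label{eq.cover}
J_Y(\Delta)=\Tr_h\big(h_*(J_{Y/X_1}\otimes\cO_{X_1}(-h^*\Gamma))\big).
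\end{equation}
So any normal $Y$ that is sufficient for $X_1$ works. If $X$ is of finite type over an excellent scheme of dimension at most two, then $Y$ is dominated by a regular alteration \cite{dJ}.

In characteristic $p$, choose a normal finite separable cover $Y\to X_1$ for which the support of $J_{Y/X_1}/\tau(\omega_{X_1})$ is minimal. Suppose that $R$ is the local ring at a generic point of this support. Then $N(R)/N_Y(R)$ has finite length. Every element of $(\ux)R^+\cap R$ lies in $(\ux)S$ for a finite separable extension $S$ \cite{Sin}. So a further finite separable cover kills $N(R)$ and shrinks the support. Hence the support is empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.properties}]
(a) Argue as in Lemma \ref{lem.zero}. For a finite map $\mu\colon Y''\to Y_1$ of normal alterations in characteristic zero, and with $\Gamma_1$ the pullback of $\Gamma$ to $Y_1$, the normalized trace splits $\cO_{Y_1}(\lfloor\Gamma_1\rfloor)\to\mu_*\cO_{Y''}(\lfloor\mu^*\Gamma_1\rfloor)$. So $J_{Y''}(\Delta)=J_{Y_1}(\Delta)$. By flattening, the intersection over alterations equals the intersection over proper birational maps, which defines the multiplier ideal.

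(b) Let $R=\cO_{X,x}$, and localize $X_1$ over $x$. By \eqref{eq.plus} and duality, the completion of $\tau(\omega_{X_1})$ is the intersection of the completions of $J_{Y/X_1}$ over finite covers $Y$. Maps of finite $\widehat R$-modules commute with filtered intersections, again by Matlis duality. So \eqref{eq.cover} gives
\begin{equation}\label{eq.finite}
\tau(X;\Delta)\widehat R=\bigcap_{Y\text{ finite}}J_Y(\Delta)\widehat R.
\end{equation}
Applying this to $\Spec\widehat R$ and using regular base change, proved next, gives (b).

(c) Compatibility with regular base change follows from \eqref{eq.cover} and Proposition \ref{prop.regular}, applied to the components of $X_1\times_XX'$.

For the perturbation, \eqref{eq.cover} reduces us to the case $\Delta=-K_X$. The modules $\tau(X;\Delta+\varepsilon G)\subseteq\tau(\omega_X)$ increase as $\varepsilon$ decreases, so they equal a fixed $\tau'$ for small $\varepsilon$. At points of characteristic zero, $\tau'=\tau(\omega_X)$ by (a) and a log resolution. Let $R$ be the local ring at a point of residue characteristic $p$, and let $g$ define $G$ there. By \eqref{eq.cover} and duality, the annihilator of $\tau(X;\Delta+\frac1qG)$ in $H^d_\fm(R)$ consists of the $\eta$ with $g^{1/q}\eta=0$ in $H^d_\fm(R^+)$. By Theorem \ref{thm.perturb}, the annihilator of $\tau'$ is therefore $N(R)$. So $\tau'=\tau(\omega_X)$.
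\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.splinter}]
Normal rings containing $\bQ$ are splinters. Let $R=\cO_{X,x}$ have residue characteristic $p$. For a normal finite cover $Y=\Spec S$, the ideal $J_Y(0)$ is the image of evaluation at $1$ on $\Hom_R(S,R)$. So \eqref{eq.finite} shows that $R$ is a splinter if and only if $\tau(X;0)_x=R$.
\end{proof}

\begin{remark}
It is not enough to assume that the local rings of $X$ are excellent. Hochster's construction \cite{Hoc73} gives a two-dimensional Noetherian domain $R\supseteq\mathbb C$ with infinitely many maximal ideals, in which each nonzero element lies in only finitely many of them. One can arrange that the local ring at each maximal ideal is the vertex of the cone over a smooth plane cubic over a field. Then $R$ is normal and Gorenstein. Any alteration $Y$ is finite over a dense open set, so $J_Y=\omega_R$ at all but finitely many maximal ideals. Blowing up one of those maximal ideals gives a smaller image there.
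\end{remark}

\section{Further questions}

Our theorem treats one divisor $\Delta$ at a time. For $F$-finite schemes, one alteration serves for a whole ray of divisors \cite{STZ}.

\begin{question}[Jumping numbers]
Let $G\geq0$ be Cartier. In mixed characteristic, does one alteration compute $\tau(X;\Delta+tG)$ for all $t\geq 0$?
\end{question}

Any alteration dominating a sufficient one is sufficient. So the alteration in the Main Theorem can be chosen regular whenever every alteration of $X$ is dominated by a regular one. We do not prove that this is so for all excellent schemes. Our construction also gives no bound on the degree.

\begin{question}[Degrees]
For $X$ of finite type over $\bZ_p$, can the degree of a sufficient alteration be bounded in terms of $p$ and the equations of $X$?
\end{question}

\end{document}
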